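\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Recurrence coefficients on real Julia sets]{Limit periodicity of recurrence coefficients on real Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F10, 42C05, 47B36}
\keywords{Julia sets, orthogonal polynomials, limit periodic Jacobi matrices}

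\begin{abstract}
We give an extremal formula for the orthogonal polynomials of all degrees associated with the equilibrium measure of a real generalized Julia set. It implies that the recurrence coefficients are limit periodic, at an exponential rate, for every uniformly expanding sequence of polynomials. For a single polynomial with real Julia set, expanding or not, they are limit periodic unless the Julia set is an interval. This proves a conjecture of Bellissard. We also construct a regular quadratic sequence whose coefficients are not even asymptotically almost periodic, which disproves a conjecture of Alpan, Goncharov and \c{S}im\c{s}ek.
\end{abstract}
\maketitle

\section{Introduction}

Let $(f_n)$ be a sequence of polynomials of degrees $d_n\geq 2$, and put $F_n=f_n\circ\dots\circ f_1$ and $D_n=d_1\cdots d_n$. The \emph{generalized Julia set} $J_{(f_n)}$ consists of the points at which $(F_n)$ fails to be normal. In the \emph{autonomous} case $f_n=f$ it is the usual Julia set $J_{(f)}$. When such a set is real and non-polar, the monic orthogonal polynomials of its equilibrium measure satisfy
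\begin{equation}\label{rec}
P_{k+1}(x)=(x-b_{k+1})P_k(x)-a_k^2P_{k-1}(x),\qquad a_0:=0 .
\end{equation}

Barnsley, Geronimo and Harrington \cite{BGH82} found that, in the autonomous case, $P_{D_n}$ is an affine function of $F_n$. Alpan and Goncharov \cite[Theorem 3.3]{AG} proved this for all polynomial sequences that are regular in the sense of Br\"uck and B\"uger \cite{BB}. They also showed that $a_k$ and $b_k$ can be computed from the moments. These results do not describe the behavior of the coefficients for large $k$.

Bellissard conjectured that the coefficients are almost periodic whenever $J_{(f)}$ is a totally disconnected subset of $\mathbb{R}$; see \cite[Section 3]{AG2} for this form of the conjecture and \cite{BGVY,PVY} for the expanding case. Limit periodicity was established for $z^2-c$ with $c>3$ and for suitably rescaled Chebyshev polynomials, see \cite{BeBM,BaBM,BGH85}. The most general result known to us is due to Peherstorfer, Volberg and Yuditskii \cite{PVY}, who also mention an unpublished thesis of Herndon. Normalize the convex hull of $J_{(f)}$ to be $[-1,1]$, so that $f$ is expanding exactly when all its critical values have modulus greater than $1$. They proved limit periodicity when these moduli are at least $10$, and their argument applies to sequences as well. The general expanding case is described as open in the recent paper \cite{EKLY}.

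For sequences, Alpan, Goncharov and \c{S}im\c{s}ek \cite[Conjecture 3.3]{AGS} conjectured asymptotic almost periodicity for all the sets $K(\gamma)$ of \cite{Gon}. Problem 5 in \cite{AG2} asks for a proof of the same property for every regular sequence whose Julia set is a real Cantor set.

We settle all these questions. Only real Julia sets are considered. After the preliminaries of Section 2, we obtain in Section 3 a formula for $P_{k+1}/P_k$ that is valid for every $k$. Its starting point is the description of the blocks of the Jacobi matrix by a measure on the critical points, which is taken from \cite{PVY}. The new step is to add one atom to this measure. The renormalization then becomes, up to normalization, a monotone homogeneous map on positive functions.

In Section 4 we prove limit periodicity, with an exponential rate, for every sequence whose critical values have modulus at least some $\lambda>1$ (Theorem \ref{expanding}). The degrees are arbitrary and regularity is not needed. In Section 5 we allow critical points on the Julia set of a single polynomial and prove Bellissard's conjecture in full, although without a rate (Theorem \ref{autonomous}). Section 6 shows that, for sequences, uniform expansion cannot simply be dropped: both the conjecture of \cite{AGS} and the assertion of Problem 5 in \cite{AG2} are false (Theorem \ref{counter}).

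\section{Preliminaries}

A sequence is \emph{limit periodic} if it is a uniform limit of periodic sequences. It is \emph{almost periodic} if it is the restriction of a two-sided sequence whose shifts form a precompact set in $\ell^\infty(\mathbb{Z})$, and \emph{asymptotically almost periodic} if it differs from an almost periodic sequence by a null sequence. Each of these properties implies the next.

Let $I=[-1,1]$. We denote by $\cP$ the class of real polynomials $f$ of degree $d\geq2$ such that the complex preimage $f^{-1}(I)$ lies in $I$. This class is closed under composition and contains the polynomials used in \cite[Section 5]{AG}. As is well known (see \cite{GVA}), the zeros of $f\in\cP$ are simple, its critical set $\cC=\cC_f$ consists of $d-1$ points of $(-1,1)$, and
\[
|f(c)|\geq1,\qquad f(c)f''(c)<0\qquad(c\in\cC).
\]
If $G$ is the Green function of $\overline{\mathbb{C}}\setminus I$, then $G\circ f\geq dG$ by monotonicity of Green functions. This gives the first of the inequalities
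\begin{equation}\label{growth}
|f(z)|\geq z^2,\qquad d\,(|f(z)|-1)\geq(|z|-1)|f'(z)|\qquad(z\in\mathbb{R},\ |z|\geq1).
\end{equation}
The second follows by taking the logarithmic derivative of $f\mp1$.

For a probability measure $\tilde\mu$ on $I$, define $f^*\tilde\mu$ by
\[
\int\varphi\,d(f^*\tilde\mu)=\int\mathcal{L}\varphi\,d\tilde\mu,\qquad \mathcal{L}\varphi(y)=\frac1d\sum_{f(x)=y}\varphi(x),
\]
counting multiplicities. By Newton's identities, $\mathcal{L}$ sends polynomials of degree less than $d$ to constants. Expanding in powers of $f$, we see that it sends polynomials of degree less than $sd$ to polynomials of degree less than $s$.

Let $(f_n)\subset\cP$. As in \cite[Theorem 4.1]{AG}, each moment of $f_{n+1}^*\cdots f_m^*\tilde\mu$ is independent of $m$ and $\tilde\mu$ for large $m$. Hence these measures converge to a measure $\mu_n$ as $m\to\infty$, and
\begin{equation}\label{balanced}
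\mu_{n-1}=f_n^*\mu_n .
\end{equation}
The measures $\mu_n$ have no atoms, since polynomials in $\cP$ have only simple critical points. The inequality $G\circ F_{n+1}\geq2\,G\circ F_n$ shows that $J_{(f_n)}=\bigcap_nF_n^{-1}(I)$. If $\tilde\mu$ is the arcsine measure, then $F_n^*\tilde\mu$ is the equilibrium measure of $F_n^{-1}(I)$. So $\mu_0$ is the equilibrium measure of $J_{(f_n)}$ whenever this set is non-polar, see \cite[Theorem A.16]{Sim}. This includes all regular sequences \cite{BB}, and in particular the autonomous case.

The restriction to $\cP$ is only a normalization. Suppose that $J_{(f)}$ is real, and conjugate $f$ by an affine map so that the convex hull of $J_{(f)}$ is $I$. Then $f$ is real and all zeros of $f\mp1$ are in $I$. Thus the critical points are real and simple, the local maxima are at least $1$, and the local minima are at most $-1$. It follows that $f\in\cP$ and, by \eqref{growth}, that $f(\pm1)\in\{-1,1\}$. The same reasoning applies to a regular sequence with real Julia set, with one affine change of variable at each level.

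Finally, let $\cQ$ be the class of rational functions $q$ of the form
\begin{equation}\label{omega}
\frac1{q(z)}=\int\frac{d\omega(x)}{z-x},
\end{equation}
where $\omega$ is a probability measure with finite support in $(-1,1)$. Equivalently, $q(z)=z-b-\sum_iw_i/(z-x_i)$ with $b\in\mathbb{R}$, $w_i>0$, $x_i\in(-1,1)$ and $q(-1)<0<q(1)$. In particular, $\cQ$ is convex. For real $z$ with $|z|\geq1$ we have
\begin{equation}\label{qbound}
\sgn q(z)=\sgn z,\qquad |q(z)-z|\leq1 .
\end{equation}

For a probability measure with infinite support in $I$, the ratios
\[
q_k:=P_{k+1}/P_k
\]
belong to $\cQ$. By \eqref{rec}, the corresponding $\omega$ has mean $b_{k+1}$ and variance $a_k^2$. Conversely, every $q\in\cQ$ is such a ratio. To see this, write the finite Jacobi matrix of $\omega$ in reverse order, and continue it with zeros on the diagonal and with off-diagonal entries so small that the norm stays below $1$.

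\section{Orthogonal polynomials of all degrees}

For a positive measure $\sigma$ on $\mathbb{R}$ with more than $j$ points in its support, let
\[
\cE_j(\sigma)=\min\Big\{\int p^2\,d\sigma:\ p\text{ is real and monic of degree }j\Big\},\qquad\cE_{-1}:=1 .
\]
Given $f\in\cP$ of degree $d$, $q\in\cQ$ and a real $z$ with $|z|\geq1$, we define measures in the variable $x$ by
\begin{equation}\label{sigma}
\sigma=\sum_{c\in\cC}\frac{d\,|q(f(c))|}{|f''(c)|}\,\delta_c,\qquad
\sigma_z=\frac{\sigma}{|z-x|}+\frac{d\,|q(f(z))|}{|f'(z)|}\,\delta_z .
\end{equation}
For $0\leq r<d$ we set
\begin{equation}\label{Phi}
\Phi_{f,r}\,q(z)=\sgn z\cdot\frac{\cE_r(\sigma_z)}{\cE_{r-1}(\sigma)} .
\end{equation}
Let $p_z$ be the extremal polynomial for $\cE_r(\sigma_z)$. Let $R_0,\dots,R_{d-2}$ be the monic orthogonal polynomials of $\sigma$, and $R_{d-1}(x)=\prod_{c\in\cC}(x-c)$.

The case $r=0$ of the next theorem is contained in \cite[Sections 2 and 3]{PVY}; see also \cite{GVA}. We prove it along with the rest.

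\begin{theorem}\label{formula}
Let $f\in\cP$, let $\tilde\mu$ be a probability measure with infinite support in $I$, and let $\mu=f^*\tilde\mu$. Mark the quantities related to $\tilde\mu$ with a tilde, and take $q=\tilde q_s$ in \eqref{sigma}. Then $\sigma$ has mass $a_{sd+1}^2$ and
\[
q_{sd+r}=\Phi_{f,r}\,\tilde q_s\qquad(0\leq r<d).
\]
In particular, $\Phi_{f,r}$ maps $\cQ$ into itself. Moreover, for $r\geq1$,
\begin{equation}\label{pz}
p_z=R_r-\tau R_{r-1},\qquad\text{where }\tau=\Phi_{f,r}\,q(z).
\end{equation}
\end{theorem}

\begin{proof}
Let $n=sd$ and let $\ell$ be the leading coefficient of $f$. Put $h_k=\int P_k^2\,d\mu$ and $H_k(z)=\int P_k(x)(z-x)^{-1}d\mu(x)$. The properties of $\mathcal{L}$ and the identity $\sum_{f(x)=y}(z-x)^{-1}=f'(z)/(f(z)-y)$ give
\[
P_n=\ell^{-s}\tilde P_s\circ f,\qquad h_n=\ell^{-2s}\tilde h_s,\qquad H_n=\ell^{-s}\,\frac{f'}{d}\,\tilde H_s\circ f .
\]

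Let $B$ be the block of the Jacobi matrix of $\mu$ with diagonal $b_{n+2},\dots,b_{n+d}$. The leading principal minors $S_j$ of $z-B$, with $S_{-1}=0$ and $S_0=1$, solve
\begin{equation}\label{blockrec}
y_j=(z-b_{n+j+1})\,y_{j-1}-a_{n+j}^2\,y_{j-2},\qquad1\leq j\leq d-1 .
\end{equation}
So do $P_{n+j+1}$ and $H_{n+j+1}$. Since $P_{n+1}H_n-P_nH_{n+1}=h_n$, we get
\[
h_nS_{d-1}=P_{n+d}H_n-P_nH_{n+d}=\ell^{-2s-1}\,\tilde h_s\,f'/d .
\]
Thus $S_{d-1}=f'/(d\ell)=R_{d-1}$.

Next, $P_{n+d}=S_{d-1}P_{n+1}-a_{n+1}^2S^*P_n$, where $S^*$ is the minor of $z-B$ obtained by deleting the first row and column. Let $\sigma_B$ be the spectral measure of $B$ at the first basis vector. Dividing by $S_{d-1}P_n$, we obtain
\begin{equation}\label{r0}
q_n(z)=\frac{d\,\tilde q_s(f(z))}{f'(z)}+a_{n+1}^2\int\frac{d\sigma_B(x)}{z-x}.
\end{equation}
The left side has no pole at $c\in\cC$, because $|f(c)|\geq1$ and hence $P_n(c)\neq0$. Comparing residues gives $a_{n+1}^2\sigma_B=\sigma$. Therefore $S_j=R_j$, and \eqref{r0} is the assertion for $r=0$.

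Now let $r\geq1$, $\varepsilon=\sgn z$ and $y_j=\varepsilon\int R_j\,d\sigma_z$ for $j\geq0$, so that $y_0=q_n(z)$. We have $\varepsilon(z-x)\sigma_z=\sigma$. Also, $\int R_{j-1}\,d\sigma$ equals $a_{n+1}^2$ for $j=1$ and vanishes for $j\geq2$. Integrating the recurrence for $R_j(x)$, we therefore find that $y_j$ solves \eqref{blockrec} with $y_{-1}:=1$. Hence $y_j=P_{n+j+1}(z)/P_n(z)$.

It follows that $p=R_r-q_{n+r}(z)R_{r-1}$ is orthogonal to $1$ in $L^2(\sigma_z)$. It is also orthogonal to $(z-x)x^j$ for $0\leq j\leq r-2$, so $p=p_z$. Finally,
\[
\cE_r(\sigma_z)=\int p\cdot(x-z)R_{r-1}\,d\sigma_z=-\varepsilon\int pR_{r-1}\,d\sigma=\varepsilon\,q_{n+r}(z)\,\cE_{r-1}(\sigma).\qedhere
\]
\end{proof}

Together with \eqref{balanced}, this gives the following.

\begin{corollary}\label{digits}
Let $(f_n)\subset\cP$, let $q_s^{(n)}$ be the ratios associated with $\mu_n$, and let $q_k=q_k^{(0)}$. If $k=r_1+r_2D_1+\dots+r_nD_{n-1}+sD_n$ with $0\leq r_j<d_j$, then
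\[
q_k=\Phi_{f_1,r_1}\circ\dots\circ\Phi_{f_n,r_n}\big(q_s^{(n)}\big).
\]
\end{corollary}

If $D_n>k$, then $s=0$, and $q_0^{(n)}(z)$ is $z$ minus the mean of the zeros of $f_{n+1}$. Thus the corollary determines every $P_k=q_0\cdots q_{k-1}$ from the digits of the indices.

\section{Expanding sequences}

Fix $\lambda>1$. Let $X=\{z\in\mathbb{R}:|z|\geq\lambda\}$, and let $\cP_\lambda$ consist of those $f\in\cP$ whose critical values lie in $X$. All constants in this section depend only on $\lambda$.

With $f$, $q$ and $r$ we associate the probability measures
\begin{equation}\label{nu}
\nu_z=\frac{p_z^2\,\sigma_z}{\cE_r(\sigma_z)},\qquad
\nu_\infty=\begin{cases}R_{r-1}^2\,\sigma/\cE_{r-1}(\sigma)&\text{if }r\geq1,\\ \delta_\infty&\text{if }r=0,\end{cases}
\end{equation}
and we write $\pi_z=\nu_z(\{z\})$. These measures will describe the derivative of $\Phi_{f,r}$.

\begin{lemma}\label{overlap}
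There are $M\geq2$ and $\eta\in(0,1)$ such that the following holds for all $f\in\cP_\lambda$, $q\in\cQ$, $0\leq r<\deg f$ and $z,z'\in X$.
\begin{enumerate}[label=(\alph*)]
\item If $r=0$, then $1-\pi_z\leq2/(|z|+1)$. If $r\geq1$, then the total variation of $\nu_z-\nu_\infty$ is at most $M/|z|$.
\item Either $\sum_{c\in\cC}\min\{\nu_z(\{c\}),\nu_{z'}(\{c\})\}\geq\eta$, or $\min\{\pi_z,\pi_{z'}\}\geq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=(\lambda-1)/(\lambda+1)$, $\tau=\Phi_{f,r}\,q(z)$ and $\tau'=\Phi_{f,r}\,q(z')$. For $r=0$, \eqref{growth} and \eqref{qbound} give
\[
\pi_z=\frac{d\,|q(f(z))|}{|f'(z)|\,|\tau|}\geq\frac{|z|-1}{|z|+1}\geq\kappa,
\]
which proves both parts.

Let $r\geq1$. Divide $R_{r-1}$ and $R_r$ by $\cE_{r-1}(\sigma)^{1/2}$ and call the results $e_0$ and $e_1$. They are orthogonal in $L^2(\sigma)$, with $\|e_0\|=1$ and $a:=\|e_1\|\leq\|xe_0\|\leq1$. By \eqref{pz},
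\begin{equation}\label{nuC}
\nu_z|_{\cC}=\frac{\tau}{z-x}\,\phi_z^2\,\sigma,\qquad\phi_z:=e_0-e_1/\tau .
\end{equation}
Here $|\tau/(z-x)-1|\leq2/(|z|-1)$ and $\|\phi_z-e_0\|\leq1/(|z|-1)$. So the variation of $\nu_z-\nu_\infty$ on $\cC$ is $O(1/|z|)$. Both measures have mass one, so $\pi_z$ obeys the same bound. This proves (a).

By \eqref{nuC}, $\nu_z\geq\kappa\phi_z^2\sigma$, and hence $\|\phi_z\|^2\leq1/\kappa$. Let $W=\int|\phi_z\phi_{z'}|\,d\sigma$. The Cauchy--Schwarz inequality gives
\[
W^2\leq\frac2\kappa\int\min\{\phi_z^2,\phi_{z'}^2\}\,d\sigma,
\]
so the sum in (b) is at least $\kappa^2W^2/2$. By symmetry, it suffices to bound $W$ from below when $\pi_z$ is small.

Since $\int\phi_z\phi_{z'}\,d\sigma=1+a^2/(\tau\tau')$, we have $W\geq1/2$ if $|\tau\tau'|\geq2$. We may therefore assume that
\begin{equation}\label{taus}
\lambda-1\leq|\tau|,|\tau'|\leq2/(\lambda-1).
\end{equation}
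Let $G_{ij}=\int e_ie_j(z-x)^{-1}d\sigma$. Then $|G_{01}|\leq1/(\lambda-1)$ and
\begin{equation}\label{det}
G_{00}G_{11}-G_{01}^2=G_{01}.
\end{equation}
Indeed, both sides vanish if $a=0$. If $a>0$, then $e_0$ and $e_1/a$ are consecutive orthonormal polynomials. By the Schur complement formula, the compression of $(z-x)^{-1}$ to their span is the inverse of a $2\times2$ matrix with off-diagonal entries $-a$. This is \eqref{det}.

Set $\alpha=\tau G_{00}-G_{01}$ and $\beta=G_{11}/\tau-G_{01}$. From \eqref{nuC} and \eqref{det} we get
\[
\alpha+\beta=1-\pi_z,\qquad\alpha\beta=\pi_zG_{01},\qquad\int\frac{\phi_z\phi_{z'}}{z-x}\,d\sigma=\frac\alpha\tau+\frac\beta{\tau'} .
\]
By the first two identities, when $\pi_z$ is small, one of $\alpha,\beta$ is $O(\pi_z)$ and the other is $1+O(\pi_z)$. The third identity and \eqref{taus} then give $W\geq(\lambda-1)^2/4$, provided that $\pi_z$ is below a constant depending only on $\lambda$.
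\end{proof}

The next proof uses a pair of seminorms in the manner of Doeblin and Fortet \cite{DF}.

\begin{lemma}\label{contraction}
There are $C>0$ and $\theta\in(0,1)$ such that every composition $\Phi=\Phi_{f_1,r_1}\circ\dots\circ\Phi_{f_n,r_n}$ with $f_j\in\cP_\lambda$ satisfies
\[
\sup_X|\Phi q^0-\Phi q^1|\leq C\theta^n\qquad(q^0,q^1\in\cQ).
\]
\end{lemma}

\begin{proof}
We work with real functions $g$ on $X$ for which $N(g):=\sup_X|zg(z)|$ is finite, and we put $g(\infty)=0$. Let $\osc g=\sup g-\inf g$. Note that $\sup|g|\leq\osc g$.

For $0\leq t\leq1$ let $q^t=(1-t)q^0+tq^1\in\cQ$ and $g_t=\partial_t\log|q^t|$. By \eqref{qbound}, $N(g_t)\leq2\lambda/(\lambda-1)$. When the weights of a measure are varied, the derivative of $\cE_j$ is the integral of the squared extremal polynomial against the derivative of the measure. Hence \eqref{Phi} and the chain rule give
\[
\partial_t\log|\Phi q^t|=\Lambda_1\cdots\Lambda_n\,g_t ,
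\]
where each $\Lambda_j$ has the form $\Lambda g(z)=\int g\circ f\,d(\nu_z-\nu_\infty)$ with $f=f_j$, $r=r_j$ and some $q\in\cQ$.

Part (a) of Lemma \ref{overlap} and the bound $|f(z)|\geq\lambda|z|$ yield
\[
N(\Lambda g)\leq\lambda^{-1}N(g)+M\osc g .
\]
Either alternative in part (b) yields
\[
|\Lambda g(z)-\Lambda g(z')|\leq(1-\eta)\osc g+\eta\,|g(f(z))-g(f(z'))| .
\]
In particular, $\osc\Lambda g\leq\osc g$. Let $M_1=M/(1-\lambda^{-1})$. Iterating these inequalities, we obtain for a product $\Pi$ of $L$ such operators
\begin{align*}
N(\Pi g)&\leq\lambda^{-L}N(g)+M_1\osc g,\\
\osc\Pi g&\leq(1-\eta^L)\osc g+2\eta^L\lambda^{-L}N(g).
\end{align*}
Choose $L$ with $\lambda^L\geq16M_1$, and use the norm $\max\{\osc g,\ N(g)/(4M_1)\}$. Then each $\Lambda$ has norm at most $1$, and each $\Pi$ has norm at most $1-\eta^L/2$. So $N(\partial_t\log|\Phi q^t|)=O(\theta^n)$ with $\theta=(1-\eta^L/2)^{1/L}$. Since $|\Phi q^t(z)|\leq2|z|$, integration in $t$ finishes the proof.
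\end{proof}

\begin{theorem}\label{expanding}
For every $\lambda>1$ there are $C>0$ and $\theta\in(0,1)$ with the following property. For any sequence $(f_n)\subset\cP_\lambda$, the recurrence coefficients of $\mu_0$ satisfy
\[
|a_k^2-a_{k'}^2|+|b_{k+1}-b_{k'+1}|\leq C\theta^n
\]
whenever $k,k'\geq0$ and $k\equiv k'\pmod{D_n}$. In particular, $(a_k)$ and $(b_k)$ are limit periodic.
\end{theorem}

\begin{proof}
The indices $k$ and $k'$ have the same first $n$ digits. By Corollary \ref{digits} and Lemma \ref{contraction}, $|q_k-q_{k'}|\leq C\theta^n$ on $X$. Letting $z\to\infty$ gives the bound for $b_{k+1}-b_{k'+1}$. For $k\geq1$, \eqref{rec} gives
\[
a_k^2=q_{k-1}(\lambda)\,\big(\lambda-b_{k+1}-q_k(\lambda)\big).
\]
Both factors are bounded, and both change by $O(\theta^n)$ when $k$ is replaced by $k'\geq1$. If $k'=0$, the second factor is $O(\theta^n)$, because $q_0(\lambda)=\lambda-b_1$.
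\end{proof}

\section{Autonomous Julia sets}

Let $J_{(f)}$ be real and not an interval, and normalize $f$ as in Section 2. Then some critical value has modulus greater than $1$, since otherwise $f(I)\subset I$. Other critical values may be equal to $\pm1$. We then have to control the numbers $q_k(\pm1)$, for which \eqref{qbound} gives no lower bound. We do this by a compactness argument.

Replace $f$ by $f\circ f$, which does not change the Julia set, and let $d$ be the new degree. Let $E$ be the set of critical values of $f$ that lie in $\{-1,1\}$. After this replacement, $f(E)\subset E$, and $f|_E$ is either the identity or a constant. By Theorem \ref{expanding} we may assume that $E\neq\emptyset$.

Choose $\lambda>1$ so that all other critical values lie in $X$, and fix one of them, $v\in X$. The set $Y=X\cup E\cup\{\infty\}$ is compact in $\overline{\mathbb{C}}$, and $f(Y)\subset Y$.

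For a positive function $u$ on $Y$, define $\sigma$ and $\sigma_z$ by \eqref{sigma} with $|y|u(y)$ in place of $|q(y)|$. Put $\Psi_ru(z)=\cE_r(\sigma_z)/|z|$ for finite $z\in Y$. Put $\Psi_ru(\infty)=\cE_{r-1}(\sigma)$ for $r\geq1$, and $\Psi_0u(\infty)=u(\infty)$. The maps $\Psi_r$ are monotone and homogeneous of degree one. The functions $u_k(z)=q_k(z)/z$ satisfy $u_k(\infty)=1$ and, by Theorem \ref{formula},
\begin{equation}\label{urec}
u_{kd+r}=\Psi_ru_k/\Psi_ru_k(\infty).
\end{equation}

By \eqref{omega}, the $u_k$ are equicontinuous on $Y$. Moreover, $0<u_k\leq2$, and $u_k\geq1-1/\lambda$ off $E$. Let
\[
\xi_k=\frac{u_k|_E}{\sum_{e\in E}u_k(e)},\qquad\bx_k=(u_k,\xi_k).
\]
The closure $\Sigma$ of $\{\bx_k:k\geq0\}$ in $C(Y)\times\mathbb{R}^E$ is compact. The \emph{type} of $(u,\xi)\in\Sigma$ is the set $A\subset E$ on which $u$ vanishes. Let $\Sigma_A$ be the set of points of type $A$, and let
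\[
r_A=\#\{c\in\cC:f(c)\notin A\}\geq1 .
\]

For positive weights $w$ on a fixed finite set $S\subset\mathbb{R}$, Heine's formula \cite[Chapter II]{Sz} reads
\begin{equation}\label{heine}
\cE_j(w)=\frac{\Delta_{j+1}}{\Delta_j},\qquad
\Delta_j=\sum_{\substack{T\subset S\\|T|=j}}\ \prod_{x\in T}w(x)\prod_{\substack{x,y\in T\\x<y}}(x-y)^2 .
\end{equation}
Keeping the leading terms, we get two consequences.
\begin{enumerate}[label=(H\arabic*)]
\item $\cE_j(w)$ is comparable to the $(j+1)$-st largest weight, with constants depending only on $S$.
\item Let $S$ be the disjoint union of $S_1$ and $S_2$, and let $\epsilon_n\to0$. Suppose that $w_n\to w'>0$ on $S_1$ and $w_n/\epsilon_n\to w''>0$ on $S_2$. Then $\cE_j(w_n)\to\cE_j(w')$ for $j<|S_1|$. For $|S_1|\leq j<|S|$ we have $\cE_j(w_n)/\epsilon_n\to\cE_{j-|S_1|}(p^2w'')$, where $p(x)=\prod_{y\in S_1}(x-y)$.
\end{enumerate}

\begin{lemma}\label{types}
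\begin{enumerate}[label=(\alph*)]
\item The sets $\Sigma_A$ with $A\neq\emptyset$ are compact, and $\xi>0$ on $\Sigma_E$.
\item For $0\leq r<d$, the map $\bx_k\mapsto\bx_{kd+r}$ extends to a continuous map $\Phi_r:\Sigma\to\Sigma$. It sends $\Sigma_A$ into $\Sigma_A$ if $r=r_A$, and into $\Sigma_\emptyset$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w_1\geq\dots\geq w_{d-1}$ be the numbers $u_k(f(c))$, $c\in\cC$, and let $e\in E$. Since $f(e)$ is a critical value, $u_k(f(e))$ already occurs in this list. By (H1), $u_{kd}(e)$ is comparable to $w_1$, hence to $1$. For $r\geq1$, $u_{kd+r}(e)$ is comparable to $1$ if $u_k(f(e))\geq w_r$, and to $w_{r+1}/w_r$ otherwise. The last ratio does not depend on $e$. So there is $\kappa_0>0$ such that every $\bx_k$, and therefore every $(u,\xi)\in\Sigma$, satisfies
\[
\max_Eu\geq\kappa_0\quad\text{or}\quad\min_E\xi\geq\kappa_0 .
\]
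The set $\Sigma_E$ is clearly closed, and on it the second alternative holds. If $A=\{e\}\neq E$, then $\xi(e)=0$ on $\Sigma_A$. Hence $\Sigma_A$ is given by the closed conditions $u(e)=0$, $u(-e)\geq\kappa_0$.

(b) For points of type $\emptyset$, continuity follows from \eqref{urec}, \eqref{heine} and equicontinuity, and the image has type $\emptyset$. Let $\bx_{k_n}\to\by\in\Sigma_A$ with $A\neq\emptyset$, and put $\epsilon_n=\sum_{e\in A}u_{k_n}(e)$. By (a), $u_{k_n}/\epsilon_n$ converges on $A$ to a positive limit determined by $\by$. So (H2) applies to \eqref{urec} at each finite $z\in Y$.

The denominator has order $1$ if $r\leq r_A$, and order $\epsilon_n$ otherwise. The same is true of the numerator when $f(z)\notin A$. When $f(z)\in A$, the numerator has order $1$ if $r<r_A$, and order $\epsilon_n$ otherwise. In every case the leading coefficient is positive and depends only on $\by$, $r$ and $z$.

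Using equicontinuity again, we conclude that both coordinates of $\bx_{k_nd+r}$ converge to limits determined by $\by$. This gives the continuous extension. The type of $\Phi_r\by$ is $E\cap f^{-1}(A)$ if $r=r_A$, and $\emptyset$ otherwise. If $f|_E$ is the identity, then $E\cap f^{-1}(A)=A$. If $f|_E$ is constant, then only the types $\emptyset$ and $E$ occur in $\Sigma=\bigcup_r\Phi_r(\Sigma)$, and the same equality holds.
\end{proof}

On $\Sigma_\emptyset$, where $\xi$ is determined by $u$, we use Hilbert's projective metric
\[
\varrho(\by,\by')=\osc_Y\log(u/u'),
\]
whose application to positive maps goes back to Birkhoff \cite{Bir}. It is continuous on $\Sigma_\emptyset\times\Sigma_\emptyset$. The maps $\Phi_r$ do not increase it, since the $\Psi_r$ are monotone and homogeneous.

\begin{lemma}\label{rigid}
Let $\by_0,\by_0'\in\Sigma_\emptyset$, and let $\by_{t+1}=\Phi_{r_t}\by_t$ and $\by_{t+1}'=\Phi_{r_t}\by_t'$ for $t\geq0$. If $\varrho(\by_t,\by_t')$ does not depend on $t$, then $\by_0=\by_0'$.
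\end{lemma}

\begin{proof}
Suppose that the distance is positive. Let $u,u'$ be the first coordinates of $\by_t,\by_t'$. Let $M_t^+$ and $M_t^-$ be the sets where $u/u'$ attains its maximum $m^+$ and its minimum $m^-$. They are closed, nonempty and disjoint. Define $\nu_z$ by \eqref{nu} from $u$ and $r=r_t$. We claim that
\begin{equation}\label{propagate}
z\in M_{t+1}^\pm\quad\Longrightarrow\quad f(\supp\nu_z)\subset M_t^\pm .
\end{equation}
As the distance is preserved, $z\in M_{t+1}^+$ means that $\Psi_ru(z)=m^+\Psi_ru'(z)$. For finite $z$, with primes referring to $u'$, there is then equality throughout in
\[
\cE_r(\sigma_z)\leq\int(p_z')^2\,d\sigma_z\leq m^+\int(p_z')^2\,d\sigma_z' .
\]
Hence $p_z'=p_z$, and $u=m^+u'$ at $f(x)$ for each node $x$ with $p_z(x)\neq0$. The cases of $z=\infty$ and of the minimum are treated in the same way.

The supports have the following properties for finite $z$.
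\begin{enumerate}[label=(\roman*)]
\item $z\in\supp\nu_z$. Indeed, $z$ is an extreme node of $\sigma_z$, and the zeros of $p_z$ lie strictly between the extreme nodes.
\item If $r=0$, then $\cC\subset\supp\nu_z$.
\item If $r\geq1$, then $\supp\nu_z$ meets $\supp\nu_\infty$, since $\int p_zR_{r-1}\,d\sigma\neq0$.
\item If $r\geq1$ and $E=\{-1,1\}$, then $\cC\subset\supp\nu_1\cup\supp\nu_{-1}$. Indeed, $R_r$ and $R_{r-1}$ have no common zero, and the values of $\tau$ at $\pm1$ have opposite signs.
\end{enumerate}
In (iii) and (iv) we used \eqref{pz}, which holds on $\Sigma_\emptyset$ by continuity.

Suppose that $M_t^+$ meets $X$ for infinitely many $t$. By (i), \eqref{propagate} and \eqref{growth}, every $M_t^+$ then contains arbitrarily large points, and so contains $\infty$. By (iii) and disjointness, all $r_t$ are zero. Each $M_{t+1}^-$ contains a finite point, so (ii) gives $v\in M_t^-$ for all $t$. But then $\infty\in M_t^-$ as well, a contradiction. The same argument applies with the signs exchanged.

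So for large $t$ neither $M_t^+$ nor $M_t^-$ meets $X$. One of the sets $M_{t+1}^\pm$ contains a finite point, so $r_t\geq1$ by (ii). By (iii), neither contains $\infty$. Hence they are $\{1\}$ and $\{-1\}$ in some order. Now (iv) gives $v\in M_t^+\cup M_t^-$, which is again a contradiction.
\end{proof}

A \emph{backward orbit} with digits $(r_j)$ is a sequence $(\by_j)_{j\geq0}$ in $\Sigma$ such that $\by_j=\Phi_{r_j}\by_{j+1}$.

\begin{lemma}\label{backward}
Let $(\by_j)$ and $(\by_j')$ be backward orbits with the same digits. If some compact subset of $\Sigma_\emptyset$ contains both $\by_j$ and $\by_j'$ for infinitely many $j$, then $\by_0=\by_0'$.
\end{lemma}

\begin{proof}
All the points lie in $\Sigma_\emptyset$, and $\varrho(\by_j,\by_j')$ increases to a finite limit $\Delta$. Choose $j_n\to\infty$ so that $\by_{j_n}$ and $\by_{j_n}'$ converge in $\Sigma_\emptyset$ and, for each $t\geq0$, the digit $r_{j_n-1-t}$ is eventually independent of $n$. Under these limiting digits, the two limit points stay at distance $\Delta$. By Lemma \ref{rigid}, $\Delta=0$.
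\end{proof}

By Lemma \ref{types}, the set
\[
\cK=\{\bx_0\}\cup\bigcup_{r\neq r'}\Phi_r\Phi_{r'}(\Sigma)
\]
is a compact subset of $\Sigma_\emptyset$. So Lemma \ref{backward} covers all digit sequences that are not eventually constant. The next lemma covers the others. The fixed point argument in its first case follows Edelstein \cite{Ed}.

\begin{lemma}\label{constant}
For each $r$, the set $\Omega=\bigcap_{n}\Phi_r^n(\Sigma)$ is a single point.
\end{lemma}

\begin{proof}
The set $\Omega$ is compact and nonempty, and $\Phi_r(\Omega)=\Omega$. Unless $kd+r=0$, the base $d$ expansion of $kd+r$, padded with zeros, contains a digit other than $r$. Hence $\Phi_r\bx_k\in\bigcup_{j\geq0}\Phi_r^j(\cK)$ for all $k$. It follows that $\Omega$ is the set of limits of sequences $\Phi_r^{j_n}\by_n$ with $\by_n\in\cK$ and $j_n\to\infty$.

Two convergent sequences in $\Sigma_\emptyset$ that stay at bounded $\varrho$-distance have limits of the same type. Since $\cK$ has finite $\varrho$-diameter, every type that occurs in $\Omega$ occurs among the limit points of the orbit of any given point of $\Sigma_\emptyset$.

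\emph{Case 1: $\Omega$ meets $\Sigma_\emptyset$.} Then the orbit of $\bx_0$ has a limit point $\by\in\Sigma_\emptyset$. The numbers $\varrho(\Phi_r^j\bx_0,\Phi_r^{j+1}\bx_0)$ decrease to a limit, which equals $\varrho(\Phi_r^t\by,\Phi_r^{t+1}\by)$ for every $t$. By Lemma \ref{rigid}, $\Phi_r\by=\by$. Comparison with this constant orbit shows that $\Omega\subset\Sigma_\emptyset$. Each point of $\Omega$ starts a backward orbit in $\Omega$ with constant digit $r$, so Lemma \ref{backward} applies.

\emph{Case 2: $\Omega$ does not meet $\Sigma_\emptyset$.} Then the orbit of $\bx_0$ approaches the union of the disjoint compact sets $\Sigma_A$, $A\neq\emptyset$. Its consecutive points are at bounded $\varrho$-distance, so it cannot pass infinitely often from the vicinity of one of these sets to that of another. Hence $\Omega\subset\Sigma_A$ for a single $A\neq\emptyset$, and $r=r_A$.

By (H2), on $\Sigma_A$ formula \eqref{urec} remains valid at $z\in Y\setminus A$ once the nodes of weight zero are removed. Each of the extremal problems $\cE_j$ then has exactly $j+1$ nodes. In this situation \eqref{heine} shows that $1/\cE_j$ is a linear combination of the reciprocals of the weights, with positive coefficients. Thus, up to normalization, $1/u$ is transformed on $Y\setminus A$ by a fixed linear map with nonnegative coefficients, and the coefficient of $1/u(v)$ is positive at every $z$. Such a map does not increase $\osc_{Y\setminus A}\log(u/u')$. It preserves this quantity only if $u/u'$ attains both extreme values at $v$, that is, only if the quantity is zero.

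Since $\Phi_r$ maps the compact set $\Omega$ onto itself, the maximum of this quantity over $\Omega\times\Omega$ is zero. So all points of $\Omega$ have the same $u$. This determines $\xi$ unless $A=E=\{-1,1\}$. In that case, by (H2), $\xi$ is transformed up to normalization by a fixed $2\times2$ matrix. Its entries are positive, because both $1$ and $-1$ are critical values. The same argument shows that $\xi$ is constant on $\Omega$.
\end{proof}

\begin{theorem}\label{autonomous}
Let $f$ be a polynomial of degree at least $2$ with $J_{(f)}\subset\mathbb{R}$. For the recurrence coefficients of the equilibrium measure of $J_{(f)}$, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item they are uniform limits of periodic sequences whose periods are powers of $\deg f$;
\item they are almost periodic;
\item $J_{(f)}$ is not an interval.
\end{enumerate}
\end{theorem}

\begin{proof}
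Clearly (a) implies (b). For an interval we have $a_1=\sqrt2\,a_2$ and $a_2=a_3=\cdots$, so (b) implies (c).

Assume (c), with the reductions made at the beginning of this section. We claim that
\begin{equation}\label{unif}
\sup\big\{\|u_k-u_{k'}\|_{C(Y)}:\ k\equiv k'\ (\mathrm{mod}\ d^n)\big\}\to0\qquad(n\to\infty).
\end{equation}
If not, there are $k_n\equiv k_n'\pmod{d^n}$ for which these norms stay bounded away from zero. Pass to a subsequence along which, for each $j$, the $j$-th digit of $k_n$ is eventually equal to some $r_j$, and
\[
\bx_{\lfloor k_n/d^j\rfloor}\to\by_j,\qquad\bx_{\lfloor k_n'/d^j\rfloor}\to\by_j' .
\]
We obtain two backward orbits with digits $(r_j)$ and $\by_0\neq\by_0'$. If $r_j\neq r_{j+1}$ for infinitely many $j$, then $\by_j,\by_j'\in\cK$ for these $j$, contrary to Lemma \ref{backward}. If $r_j=r$ for all large $j$, then $\by_j=\by_j'$ for such $j$ by Lemma \ref{constant}, and so $\by_0=\by_0'$. This proves \eqref{unif}.

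The map $\omega\mapsto u|_X$ given by \eqref{omega} is continuous and injective on the compact set of all probability measures on $I$. Hence the mean $b_{k+1}$ and the variance $a_k^2$ are uniformly continuous functions of $u_k$, and (a) follows from \eqref{unif}.
\end{proof}

\section{The sets \texorpdfstring{$K_1(\gamma)$}{K1(gamma)}}

For $v\geq1$ let $\varphi_v(z)=(1+v)z^2-v$. This polynomial belongs to $\cP$ and has the critical value $-v$. Given numbers $0<\gamma_n<1/4$, define $t_n>1$ by $\gamma_n=1/(2+2t_n)$ and take $f_n=\varphi_{t_n}$. Then $J_{(f_n)}$ is the Cantor set $K_1(\gamma)$ of \cite[Section 6]{AG}, an affine image of $K(\gamma)$. The sequence $(f_n)$ is regular if $\inf\gamma_n>0$.

By Theorem \ref{expanding}, the recurrence coefficients of $\mu_0$ are limit periodic if $\sup\gamma_n<1/4$. We show that without this condition they need not even be asymptotically almost periodic.

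Let $\cQ_0$ be the set of odd functions in $\cQ$. By \eqref{omega}, every $q\in\cQ_0$ increases on $[1,\infty)$ and satisfies there
\begin{equation}\label{odd}
z-1/z\leq q(z)\leq z .
\end{equation}
Write $\Phi_{v,r}$ for $\Phi_{\varphi_v,r}$. These maps preserve $\cQ_0$, and \eqref{Phi} becomes
\begin{equation}\label{quad}
\Phi_{v,0}\,q(z)=\frac{q(\varphi_v(z))+q(v)}{(1+v)z},\qquad
\Phi_{v,1}\,q(z)=\frac{z\,q(\varphi_v(z))}{q(\varphi_v(z))+q(v)} .
\end{equation}
Note that $\Phi_{v,0}$ fixes the function $\id(z)=z$. Powers of maps denote iterates.

We need two building blocks. The first carries a small value of $q$ from a point arbitrarily close to $1$ to a prescribed point. The second either creates a small value or only passes one on, according to a single digit.

\begin{lemma}\label{Z}
Let $0<\epsilon<1$, let $z>1$ satisfy $\sqrt{z^2-1}<\epsilon/2$, and let $z'>1$. There are $L\in\mathbb{N}$ and $v\in(1,3]$ such that $Z=\Phi_{v,0}^L$ has the following properties for all $q\in\cQ_0$:
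\begin{enumerate}[label=(\alph*)]
\item if $q(z')\leq\epsilon/4$, then $Zq(z)\leq\epsilon$;
\item $Zq(1)\geq\frac{14}{15}\,q(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\varphi_v^L$ and $D=2^L$. By Theorem \ref{formula}, $Z=\Phi_{F,0}$, that is,
\[
Zq(z)=\frac{D\,q(F(z))}{F'(z)}+\sum_{c\in\cC_F}\frac{D\,|q(F(c))|}{|F''(c)|\,(z-c)} .
\]
Taking $q=\id$ shows that $\sum_cD/(|F''(c)|(z-c))\leq z\leq2$. Hence
\[
Zq(z)\leq DF(z)/F'(z)+2\max_{c\in\cC_F}q(|F(c)|).
\]
For $v=1$, $F$ is the Chebyshev polynomial $T_D$, and $DT_D(z)/T_D'(z)\to\sqrt{z^2-1}$ as $D\to\infty$. Fix $L$ for which this ratio is less than $\epsilon/2$. For $v>1$ close to $1$ we still have $DF(z)/F'(z)<\epsilon/2$, and also $|F(c)|\leq z'$ for all $c\in\cC_F$. This gives (a). By \eqref{quad}, $Zq(1)\geq(2/(1+v))^Lq(1)$, which gives (b) for $v$ close to $1$.
\end{proof}

\begin{lemma}\label{U}
Let $N\in\mathbb{N}$ and $1<y\leq11/10$. Define $w>1$ and $z'>1$ by $\varphi_3^N(w)=11/10$ and $\varphi_3^N(\varphi_w(z'))=y$. Put $U_r=\Phi_{w,r}\circ\Phi_{3,1}^N$. Then for all $q\in\cQ_0$:
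\begin{enumerate}[label=(\alph*)]
\item $U_0q(z')\leq(3/8)^N$;
\item $U_1q(z')\leq7q(y)$;
\item if $q(1)\geq1/15$, then $U_1q(1)\geq1/14$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_i=1/\Phi_{3,1}^iq$ and $\theta_i=1/m_{i-1}(3)$. By \eqref{odd} and \eqref{quad},
\[
8/3\leq\theta_i\leq3,\qquad m_i(z)=\big(1+\theta_i\,m_{i-1}(\varphi_3(z))\big)/z .
\]
Put $\Theta=\theta_1\cdots\theta_N$ and $\beta=\sum_{i=1}^N(\theta_1\cdots\theta_i)^{-1}$, so that $1/3\leq\beta\leq3/5$.

For $x\in[1,11/10]$ let $x_i\geq1$ solve $\varphi_3^i(x_i)=x$. Since $\varphi_3'\geq8$ on $[1,\infty)$, we have $x_1\cdots x_N\leq e^{1/70}<1.02$. The recurrence therefore gives
\begin{equation}\label{mN}
\Theta\,(\beta+m_0(x))/1.02\leq m_N(x_N)\leq\Theta\,(\beta+m_0(x)).
\end{equation}
For $x=11/10$ we have $x_N=w$ and, by \eqref{odd}, $10/11\leq m_0(x)\leq110/21$. Thus
\[
\tfrac65\,\Theta\leq m_N(w)\leq6\,\Theta .
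\]

Now $z'\leq\varphi_w(z')\leq w\leq11/10$. By \eqref{quad} and monotonicity, $U_0q(z')\leq1/m_N(w)\leq(3/8)^N$. Using \eqref{mN} with $x=y$, we get
\[
U_1q(z')\leq\frac{z'\,m_N(w)}{m_N(\varphi_w(z'))}\leq1.1\cdot6\cdot1.02\,q(y)\leq7q(y).
\]
Finally, if $m_0(1)\leq15$, then \eqref{mN} with $x=1$ gives
\[
\frac1{U_1q(1)}=1+\frac{m_N(1)}{m_N(w)}\leq1+\frac56\Big(\frac35+15\Big)=14 .\qedhere
\]
\end{proof}

\begin{theorem}\label{counter}
There is a sequence $\gamma$ with $1/8\leq\gamma_n<1/4$ for which the coefficients $(a_k)$ of the equilibrium measure of $K_1(\gamma)$ are not asymptotically almost periodic.
\end{theorem}

\begin{proof}
Let $\epsilon_j=28^{1-j}/30$. Choose $z_j\in(1,11/10]$ with $(z_j^2-1)^{1/2}<\epsilon_j/2$, and choose $N_j$ with $(3/8)^{N_j}\leq\epsilon_j/4$. Lemma \ref{U} with $N=N_j$ and $y=z_{j+1}$ provides $w_j$ and $z_j'$. Lemma \ref{Z} applied to $\epsilon_j,z_j,z_j'$ then provides $L_j$ and $v_j$. The maps
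\[
V_{j,r}=\Phi_{v_j,0}^{L_j}\circ\Phi_{w_j,r}\circ\Phi_{3,1}^{N_j}
\]
have the following properties for all $q\in\cQ_0$:
\begin{enumerate}[label=(\roman*)]
\item $V_{j,0}\,q(z_j)\leq\epsilon_j$;
\item if $q(z_{j+1})\leq\epsilon_{j+1}$, then $V_{j,1}\,q(z_j)\leq\epsilon_j$;
\item if $q(1)\geq1/15$, then $V_{j,1}\,q(1)\geq1/15$.
\end{enumerate}
Define $\gamma$ by letting $(t_n)$ be the sequence
\[
z_1,\ \underbrace{v_1,\dots,v_1}_{L_1},\ w_1,\ \underbrace{3,\dots,3}_{N_1},\ \underbrace{v_2,\dots,v_2}_{L_2},\ w_2,\ \underbrace{3,\dots,3}_{N_2},\ \dots
\]
Since $1<t_n\leq3$, we have $1/8\leq\gamma_n<1/4$.

All the measures $\mu_n$ are symmetric, so $q_s^{(n)}\in\cQ_0$ and $q_0^{(n)}=\id$. By Corollary \ref{digits}, applied to $\mu_1$, there are integers $s(j,r)$ such that
\[
q^{(1)}_{s(j,r)}=V_{1,1}\circ\dots\circ V_{j-1,1}\circ V_{j,r}(\id),\qquad r=0,1 .
\]
At $z_1$ this function is at most $1/30$ for $r=0$, by (i) and (ii). It is at least $1/15$ for $r=1$, by (iii) and monotonicity. The integers $s(j,0)$ and $s(j,1)$ differ in a single binary digit, whose position tends to infinity with $j$. By Theorem \ref{formula}, $a_{2s+1}^2=q_s^{(1)}(z_1)/(1+z_1)$. Therefore
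\begin{equation}\label{jump}
\limsup_{n\to\infty}\ \sup_{k\geq1}|a_{k+2^n}^2-a_k^2|\geq\frac1{30(1+z_1)}>0 .
\end{equation}

On the other hand, $a_{k+2^n}\to a_k$ for each fixed $k\geq1$. To see this, let $\Gamma(q)=\sup_{z\geq1}z(z-q(z))$. Then $0\leq\Gamma(q)\leq1$ by \eqref{odd}, and $\Gamma(\Phi_{v,0}\,q)\leq\Gamma(q)/v$ by \eqref{quad}. Hence, for fixed $m$,
\[
\Gamma\big(q^{(m)}_{2^{n-m}}\big)\leq(t_{m+1}\cdots t_n)^{-1}\to0\qquad(n\to\infty).
\]
For $k<2^m$, apply the $m$ maps given by the digits of $k$. This yields $q_{k+2^n}\to q_k$ pointwise on $[1,\infty)$. Since $a_k^2=q_{k-1}(2)(2-q_k(2))$, the claim follows.

Suppose now that $a_k-\alpha_k\to0$ for an almost periodic sequence $(\alpha_k)$. Then $\alpha_{k+2^n}\to a_k$ for every $k\geq1$. The shifts of $(\alpha_k)$ are precompact in $\ell^\infty$, so this convergence is uniform in $k$. Consequently $\sup_{k\geq1}|a_{k+2^n}-a_k|\to0$, which contradicts \eqref{jump}.
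\end{proof}

\end{document}
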